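# Minimum fill is nearly minimum work

Claude

*Autonomous unpublished manuscript*

**Abstract.** Luce and Ng showed that minimum fill and minimum operation count in sparse Cholesky factorization cannot always be attained together, and asked how well an optimum for one approximates the other. We prove that the loss is bounded by an absolute constant in both directions, for every graph and every optimal ordering. We then give a polynomial-time algorithm whose output is simultaneously within $O(\log^2 n)$ of the minimum number of nonzeros and within $O(\log^3 n)$ of the minimum operation count. Earlier guarantees were polylogarithmic only for graphs of small maximum degree. On planar and minor-free graphs our ratios are constant, even when only fill entries are counted. On general graphs, every constant ratio is NP-hard.

## 1. Introduction

Let $G=(V,E)$ be the graph of a symmetric positive definite matrix, with $n$ vertices, $m$ edges and maximum degree $\Delta$. For $D\subseteq V$, let $N(D)$ be the set of neighbours of $D$ outside $D$, and let $N[D]=D\cup N(D)$.

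Given an elimination ordering $\pi$, let $C_\pi(v)$ be the component containing $v$ in the graph induced by $v$ and the earlier vertices. The *bag* and the *count* of $v$ are
$$B_\pi(v)=\{v\}\cup N(C_\pi(v)),\qquad c_\pi(v)=|B_\pi(v)|.$$
The bag is the nonzero pattern of the column of $v$ in the Cholesky factor [19]. Making every bag a clique gives the chordal *filled graph* $H_\pi$. Put
$$\operatorname{cost}_p(\pi)=\sum_v c_\pi(v)^p,\qquad \operatorname{width}(\pi)=\max_v c_\pi(v).$$
Then $\operatorname{cost}_1$ is the number of nonzeros of the factor and $\operatorname{cost}_2$ is the operation count. The minimum width is $\operatorname{tw}(G)+1$. The *fill* is $\operatorname{fill}(\pi)=\operatorname{cost}_1(\pi)-n-m$, and $\varphi$ denotes its minimum.

### Previous work

Minimizing $\operatorname{cost}_1$ is NP-hard (Yannakakis [22]), and so is minimizing $\operatorname{cost}_2$ (Luce and Ng [15]). Luce and Ng gave graphs on which no ordering minimizes both. They closed by asking how well optimal fill orderings approximate the optimal operation count, and vice versa. Dereniowski and Stański [7] proved a constant-factor tradeoff between size and width for interval completions. For chordal completions they showed that the exact optima can conflict.

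Gilbert [12] showed that, for bounded degree, some nested dissection ordering has within $O(\log n)$ of the minimum number of nonzeros. The table lists the best polynomial-time ratios known to me. Here $d\le\Delta$ is the degeneracy.

| Objective and graph class | Previous ratio | This paper |
|---|---|---|
| Nonzeros, all graphs | $O(\min\{\sqrt\Delta\log^4 n,\ m^{1/4}\log^{3.5}n\})$ [1] | $O(\log^2 n)$ |
| Operations, all graphs | $O(\Delta\log^6 n)$ [1] | $O(\log^3 n)$ |
| Fill, sparse graphs | $O(\Delta^{2.5}\log^4(\Delta\varphi))$ [16] | $O(d^2\log^2(d+\varphi))$ |
| Fill, planar graphs | $O(\log\varphi)$ [11] | $O(1)$ |
| Fill, fixed excluded minor | $O(\sqrt\varphi\log\varphi)$ [11] | $O(1)$ |

Better separator algorithms [9] improve the logarithms in [1], but not the polynomial factors. For fill on arbitrary graphs the best known ratio is $8\varphi$ [16]. Approximation schemes for fill and nonzeros are ruled out unless P = NP [5]. Constant ratios were ruled out under the Small Set Expansion Hypothesis [21].

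### Results

We compare orderings at all scales at once. For $t>0$ define
$$h_\pi(t)=|\{v:c_\pi(v)>t\}|,\qquad T_\pi(t)=\sum_{v:\,c_\pi(v)>t}c_\pi(v).$$
Call $\pi$ **$(\alpha,\gamma)$-universal** if $T_\pi(\alpha t)\le\gamma\, T_\sigma(t)$ for every ordering $\sigma$ and every $t>0$. Such an ordering satisfies
$$\operatorname{width}(\pi)\le\alpha(\operatorname{tw}(G)+1),\qquad \operatorname{cost}_p(\pi)\le\alpha^{p-1}\gamma\min_\sigma\operatorname{cost}_p(\sigma)\quad(p\ge1).\tag{1}$$
For the width, take $t=\operatorname{width}(\sigma)$. For $p=1$, let $t\to0$. For $p>1$, use $\operatorname{cost}_p=(p-1)\int_0^\infty t^{p-2}T(t)\,dt$.

**Theorem 1.** For every $p\ge1$ there is a constant $A_p$ such that, in every graph, every ordering minimizing $\operatorname{cost}_p$ is $(A_p,A_p)$-universal.

This answers the question of Luce and Ng. Every minimum-fill ordering has $O(1)$ times the minimum operation count. Every minimum-operation ordering has $O(1)$ times the minimum number of nonzeros. Both have width $O(\operatorname{tw}(G)+1)$.

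**Theorem 2.** An $(O(\log n),O(\log^2n))$-universal ordering can be computed in deterministic polynomial time. Given $r$ and a $K_r$-minor-free graph, an $(O(\log r),O(\log^2r))$-universal ordering can be computed in expected polynomial time.

**Theorem 3.** On $d$-degenerate graphs, minimum fill can be approximated within $O(d^2\log^2n)$ in deterministic polynomial time. In expected polynomial time one obtains the ratio $O(d^2\log^2(d+\varphi))$, and the ratio $O(r^2\log^3r)$ on $K_r$-minor-free graphs.

**Theorem 4.** For each fixed $p\ge1$, approximating the minimum of $\operatorname{cost}_p$ within any constant factor is NP-hard, even on 4-degenerate graphs. The same holds for minimum fill.

Theorem 4 is a short consequence of a recent preprint of Bonnet [4]. The other results do not depend on that preprint.

**Method and credit.** Both main proofs work one scale at a time. The vertices needed to improve an ordering at a given scale are charged to the vertices of large count in an arbitrary competitor $\sigma$, up to errors that sum geometrically. The exchange lemma adapts an argument of Bellenbaum and Diestel [2] and the pulling lemma of Korhonen and Lokshtanov [13]. We also use closure under lowest common ancestors as in [10], spreading metrics [8], region growing [14], and the separator recursion of [17].

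## 2. Tools

We drop the subscript $\pi$ when it is clear. The following facts are standard.

**(F1)** The sets $C(v)$ are the full subtrees of a rooted forest on $V$, the *elimination forest*. The parent of $v$ is the first vertex of $N(C(v))$. The bags form a tree decomposition on this forest, and $B(v)$ consists of ancestors of $v$. (A vertex counts as its own ancestor.) Passing to the parent lowers the count by at most one, and roots have count one.

**(F2)** A connected set with last vertex $v$ lies in $C(v)$.

**(F3)** Deleting vertices or edges increases no remaining count. Neither does contracting an edge $uv$, if the merged vertex takes the name and position of the later endpoint $v$.

To check the contraction, consider a remaining vertex $x$ before $v$. Its bag can gain only $v$, and only by losing $u$. The bags of $v$ and of later vertices are unchanged.

**Endings.** An *ending* of $C\subseteq V$ is an ordered subset $X\subseteq C$. The counts of its vertices are those in any ordering that lists $C\setminus X$, then $X$, then $V\setminus C$. Write $\operatorname{cost}_p(X)$ for the sum of their $p$-th powers.

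We build endings backwards by *extracting* vertices, placing each one before those already extracted. A vertex extracted from a component $D$ of the unextracted part of $G[C]$ receives count $1+|N(D)|$.

**Sweeps.** A *sweep* of an ordering visits the vertices in order and marks some of them, by any rule. When $u$ is visited, let $A_u$ be $C(u)$ minus all sets $C(u')$ with $u'$ already marked.

**Lemma 1.** The sets $A_u$ of marked vertices are disjoint. If a connected set $D$ avoids the bags of all marked vertices, then its last vertex $v$ is unmarked, $D\subseteq A_v$, and $N[D]\subseteq A_v\cup B(v)$.

*Proof.* Disjointness is immediate, and $v$ is unmarked because $v\in B(v)$. Let $u$ be marked before $v$. The set $D$ is connected, avoids $N(C(u))$, and contains $v\notin C(u)$. Hence $N[D]$ avoids $C(u)$. Now apply (F2). ∎

Say that $Z$ **$s$-splits** $X$ if $|N[D]\cap X|\le s$ for every connected set $D$ disjoint from $Z$.

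**Lemma 2 (splitting).** For every ordering $\sigma$, set $X\subseteq V$ and reals $k,s>0$, some set $Z$ with
$$|Z|\le h_\sigma(k)+k|X|/s$$
$(s+k)$-splits $X$.

*Proof.* Sweep $\sigma$, marking $u$ if $c_\sigma(u)\le k$ and $|A_u\cap X|>s$. There are at most $|X|/s$ marks. Let $Z$ consist of the marked bags and all vertices of count greater than $k$.

If a connected set $D$ avoids $Z$, its last vertex $v$ satisfies $|B_\sigma(v)|\le k$ and $|A_v\cap X|\le s$. Apply Lemma 1. ∎

**Lemma 3 (extraction).** Let $\rho$ be an ordering of a graph $J$, and let $Z\subseteq V(J)$. Suppose all ancestors of vertices of $Z$ have count at most $b$. In polynomial time we can extract a set $Y\supseteq Z$ with $|Y|\le3|Z|$ so that, at all times, every unextracted component has at most $3b$ neighbours in $J$.

*Proof.* Sweep $\rho$, marking $u$ if $|A_u\cap Z|>b$. Close the set of marks under lowest common ancestors. The resulting set $M$ has at most $2|Z|/b$ vertices, all ancestors of vertices of $Z$. Extract the bags of $M$, ancestors first and one vertex at a time, and then the rest of $Z$. At most $3|Z|$ vertices are extracted.

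The set $M'\subseteq M$ of nodes already processed is always closed under lowest common ancestors. Thus each component of the forest minus $M'$ is adjacent to at most two nodes of $M'$. By the tree decomposition property, each component of $J-\bigcup_{u\in M'}B(u)$ has at most $2b$ neighbours.

A partly extracted bag adds at most $b$ neighbours. After all the bags are extracted, each component contains at most $b$ vertices of $Z$, by Lemma 1. Extracting these also adds at most $b$ neighbours. ∎

## 3. The exchange lemma

Extracting a vertex out of turn can raise the counts of the vertices it passes. The next lemma shows that this damage can be ignored when testing optimality.

**Lemma 4 (exchange).** Let $\pi$ minimize $\operatorname{cost}_p$. Let $R$ be a connected subtree of its forest with top vertex $z$. Every ending $X$ of $C_\pi(z)$ that contains $R$ satisfies
$$\sum_{v\in R}c_\pi(v)^p\le\operatorname{cost}_p(X).$$

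*Proof.* Put $C=C_\pi(z)$, $Q=N(C)$ and $W=R\cup Q$, and work in $G[C\cup Q]$. Among the endings that contain $R$ and cost no more than the given one, choose $X$ with the fewest vertices.

*Claim. For each component $D$ of $G[C\setminus X]$ there are $|N(D)|$ disjoint paths from $N(D)$ to $W$.*

For a set $Y$, let the *torso* $G\langle Y\rangle$ be the graph on $Y$ in which two vertices are adjacent if some path joins them with no inner vertex in $Y$. Take $Y=X\cup Q$, ordered with $Q$ last. The counts of the ending $X$ equal the counts of its vertices in $G\langle Y\rangle$.

Suppose the claim fails for $D$. By Menger's theorem there is a set $S$ separating $N(D)$ from $W$ with $|S|<|N(D)|$, together with $|S|$ disjoint $N(D)$–$W$ paths, each meeting $S$ once. Let $P_s$ be the initial segment ending at $s\in S$.

Let $A$ be the set of vertices reachable from $N(D)\setminus S$ without meeting $S$. Then
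$$A\cap W=\emptyset,\qquad N(A)\subseteq S,\qquad P_s\setminus\{s\}\subseteq A.$$
Put $Y'=(Y\setminus A)\cup S$. It contains $W$. Also $|Y'|<|Y|$, because $N(D)\subseteq Y\cap(A\cup S)$.

We show that $G\langle Y'\rangle$ is a minor of $G\langle Y\rangle$. Give $s\in S$ the branch set $P_s\cap Y$, and give each other vertex of $Y'$ its singleton. These sets are nonempty, disjoint and connected in $G\langle Y\rangle$. Consider a path witnessing an edge of $G\langle Y'\rangle$. Its interior avoids $S$, so there are two cases.

- The interior is nonempty and lies in $A$. Then both ends lie in $S$. Their branch sets meet $N(D)$, which is a clique of $G\langle Y\rangle$.
- The interior avoids $A$, and hence avoids $Y$. At each end $s\in S$, extend the path along $P_s$ to the nearest vertex of $Y$. This gives a torso edge between the two branch sets.

Order $Y'$ by the last vertices of the branch sets. A vertex of $Q$ belongs only to its own branch set, so $Q$ still comes last. By (F3), $Y'\setminus Q$ is an ending of $C$ costing no more than $X$. It contains $R$ and is smaller than $X$, a contradiction. The claim follows.

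We may take the paths of the claim to meet $N(D)$ only at their first vertices. They then avoid $D$.

Now order $C$ by listing $C\setminus X$ in the order of $\pi$, followed by $X$. Let $v$ lie in a component $D$ of $G[C\setminus X]$, and let $C'$ be its new set $C(v)$. Then $C'\subseteq D\cap C_\pi(v)$. Since $v\notin R$, the set $C_\pi(v)$ avoids $W$.

Every neighbour of $C'$ inside $D$ belongs to $N(C_\pi(v))\cap D$. Every other neighbour lies in $N(D)\cap N[C_\pi(v)]$, so its path to $W$ meets $N(C_\pi(v))\setminus D$. The paths are disjoint, and therefore $|N(C')|\le|N(C_\pi(v))|$.

The new order of $C$ thus costs at most $\operatorname{cost}_p(X)+\sum_{v\in C\setminus R}c_\pi(v)^p$. Placing it in the positions occupied by $C$ in $\pi$ changes no count outside $C$, since $Q$ comes after all of $C$. The optimality of $\pi$ gives the lemma. ∎

As a first application we obtain a small explicit constant for the width.

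**Corollary.** Every minimum-fill triangulation has clique number less than $5(\operatorname{tw}(G)+1)$.

*Proof.* Assume $G$ is connected, and put $k=\operatorname{tw}(G)+1$. Let $R$ be a largest clique of the triangulation, of size $\omega$. Choose a perfect elimination ordering that ends with $R$ [18]. It minimizes $\operatorname{cost}_1$.

Some set $S$ of at most $k$ vertices leaves at most $\omega/2$ vertices of $R$ in each component of $G-S$. Extract $S$ and then $R\setminus S$. Lemma 4 gives
$$\omega(\omega+1)/2\le k^2+k\omega+\omega^2/4+\omega/2,$$
so $\omega\le(2+2\sqrt2)k$. ∎

## 4. Proof of Theorem 1

Let $\pi$ minimize $\operatorname{cost}_p$, and let $\sigma$ be any ordering. Counts, bags and the forest refer to $\pi$ unless stated otherwise. Set
$$q=\lceil p\rceil+1,\quad \lambda=\lceil384\cdot10^p\rceil,\quad \Gamma=2(5\lambda^{q+1})^p,\quad \varepsilon=\frac1{192\,\Gamma},\quad L_i=\lambda^i\ \ (i\ge0).$$

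### 4.1 Blocks

Consider the subforest induced by the vertices of count at least $L_i$. A component of it is an *$i$-block* if it contains a vertex of count at least $L_{i+q}$. Let $n_i$ be the number of $i$-blocks and $U_i$ their union.

Every $(i+1)$-block lies in an $i$-block. Put $R_i=U_i\setminus U_{i+1}$. Counts in $R_i$ lie in $[L_i,L_{i+q+1})$, and counts outside $U_i$ are less than $L_{i+q}$.

Counts fall by at most one per upward step, and roots have count one. Hence:

**(B1)** The top vertex of an $i$-block has count $L_i$.

**(B2)** An $i$-block contains at least $L_{i+q}/2$ vertices of count at least $L_{i+q}/2$.

The bag of a vertex in a block lies in the union of the block and the bag of its top vertex. By (B1) and (B2), the set $X_i=\bigcup_{v\in U_i}B(v)$ therefore has size at most $2|U_i|$.

### 4.2 One scale

Define
$$w_i=L_i^{1-p}\sum_{v\in R_i}c(v)^p,\qquad e_i=n_iL_i+n_{i+1}L_{i+1}.$$
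Note that $w_i\ge\sum_{v\in R_i}c(v)\ge L_i|R_i|$. We prove
$$w_i\le\Gamma L_i\bigl(9h_\sigma(\varepsilon L_i)+6e_i+24\varepsilon|U_i|\bigr).\tag{2}$$

Fix $i$, and write $L=L_i$, $b=L_{i+q+1}$, $k=\varepsilon L$ and $h=h_\sigma(k)$. A *region* is a component $R$ of the subforest induced by $R_i$. Let $C_R$ be the full subtree of its top vertex.

A *child* of $R$ is a vertex $u\notin R$ whose parent is in $R$. Call $u$ *shared* if $C(u)$ meets $U_i$. Let $P_R$ be $C_R$ minus the subtrees of the shared children. All counts in $P_R$ are at most $b$. The sets $P_R$ are disjoint, because each vertex of $P_R$ has its nearest $U_i$-ancestor in $R$.

The counts of the shared children of all regions sum to at most $e_i$. Indeed, a child of count at least $L$ is the top of an $(i+1)$-block, so (B1) applies. To a shared child $u$ of count less than $L$, assign a topmost $i$-block in $C(u)$. This assignment is injective: walking up from that block, $u$ is the last vertex before we re-enter $U_i$.

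For each region we build an ending of $C_R$ in three steps.

*Step 1.* Apply Lemma 3 to $G[C_R]$ with the ordering $\pi$ and the set
$$\{v\in P_R:c_\sigma(v)>k\}\ \cup\bigcup_{u\text{ shared child of }R}\bigl(N(C(u))\cap C_R\bigr).$$
This set and its ancestors in $C_R$ lie in $P_R$, so the bound $b$ applies. Let $Y_R$ be the extracted set. Then
$$y:=\sum_R|Y_R|\le3(h+e_i).$$
Since $|N(C_R)|\le b-1$, every unextracted component has at most $4b-1$ neighbours in $G$ throughout this step. Afterwards, every such component that meets $P_R$ lies inside $P_R$.

*Step 2.* Let $X=X_i\cup\bigcup_RY_R$. Lemma 2 with $s=L/4$ gives a set $Z$ that $(L/4+k)$-splits $X$, with
$$|Z|\le h+4\varepsilon(2|U_i|+y).$$
The restriction of $\sigma$ to $G[P_R\setminus Y_R]$ has all counts at most $k$. Use it in Lemma 3 to extract a set $Y'_R$ containing $Z\cap(P_R\setminus Y_R)$.

Every vertex extracted so far has count at most $4b+3k\le5b$. Over all regions, the number of these vertices is at most
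$$y+3|Z|\le9h+6e_i+24\varepsilon|U_i|.\tag{3}$$

*Step 3.* Extract the rest of $R$ in any order. To bound their counts, let $D\subseteq P_R$ be a component left after Step 2. It avoids $Z$, and it has at most $3k$ neighbours in $Y'_R$. Its other neighbours lie in $N(C_R)\cup Y_R\subseteq X$, and $R\subseteq X$ as well. Thus every $v\in R\cap D$ receives count at most
$$|N[D]\cap X|+3k\le L/4+4k\le L/2\le c(v)/2.$$

Lemma 4 now gives
$$\sum_{v\in R}c(v)^p\le\tfrac12\sum_{v\in R}c(v)^p+(5b)^p\bigl(|Y_R|+|Y'_R|\bigr).$$
Sum over the regions and use (3). Since $2(5b)^p=\Gamma L^p$, this proves (2).

### 4.3 Summing over scales

Fix $j\ge0$ and let $W_j=\sum_{i\ge j}w_i$. We sum the three terms of (2) separately. Geometric sums give
$$\sum_{i\ge j}L_i\,h_\sigma(\varepsilon L_i)\le\frac2\varepsilon T_\sigma(\varepsilon L_j),\qquad \sum_{i\ge j}L_i|U_i|\le2\sum_{l\ge j}L_l|R_l|\le2W_j.$$

For the remaining term, call an $l$-block *terminal* if it contains no $(l+1)$-block. Such a block lies in $R_l$. By (B2), it contributes at least $L_l^2(\lambda^q/2)^{p+1}$ to $w_l$.

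Every $i$-block contains a terminal $l$-block for some $l\ge i$. Conversely, a terminal $l$-block lies in exactly one $i$-block for each $i\le l$. As $\sum_{i\le l}L_i^2\le2L_l^2$, we obtain
$$\sum_{i\ge j}L_ie_i\le2\sum_{i\ge j}n_iL_i^2\le4(2/\lambda^q)^{p+1}W_j.$$

Substituting in (2),
$$W_j\le\frac{18\Gamma}{\varepsilon}T_\sigma(\varepsilon L_j)+96\cdot10^p\lambda^{p-q}\,W_j+48\varepsilon\Gamma\, W_j.$$
Each of the last two coefficients is at most $1/4$. Hence
$$T_\pi(L_{j+q})\le\sum_{v\in U_j}c(v)\le W_j\le\frac{36\Gamma}{\varepsilon}T_\sigma(\varepsilon L_j).\tag{4}$$

For $t\ge\varepsilon$, take the least $j$ with $\varepsilon L_j\ge t$. Then (4) gives
$$T_\pi(\lambda^{q+1}t/\varepsilon)\le(36\Gamma/\varepsilon)\,T_\sigma(t).$$
For $t<\varepsilon$ we have $T_\sigma(t)=\operatorname{cost}_1(\sigma)\ge n$. Then (4) with $j=0$ gives
$$\operatorname{cost}_1(\pi)\le(\lambda^q+36\Gamma/\varepsilon)\,T_\sigma(t).$$
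All constants depend only on $p$. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

### 5.1 Splitting in polynomial time

Given nonnegative vertex lengths $x$, let $\operatorname{dist}_x$ denote shortest-path length, counting both endpoints of the path.

**Lemma 5.** Given an induced subgraph $J$ of $G$ and lengths $x$, we can find a set $Z$ with $|Z|\le\beta\,x(V(J))$ such that $\operatorname{dist}_x(u,v)\le1/2$ whenever $u,v$ lie in one component of $J-Z$. Here $\beta=O(\log n)$ in deterministic polynomial time. If $G$ is $K_r$-minor-free, then $\beta=O(\log r)$ in expected polynomial time.

*Proof.* We may assume $x\ne0$. For the first bound, put $\bar x=x(V(J))/|V(J)|$. Pick a vertex, and let $\ell(u)$ be the distance from it to $u$. Define
$$I_a=\{u:\ell(u)\le a\},\qquad S_a=\{u:\ell(u)-x_u\le a<\ell(u)\},\qquad f(a)=\bar x+\int_0^a|S_t|\,dt.$$
Since $f(1/4)\le(n+1)f(0)$, some $a\in[0,1/4]$ satisfies
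$$|S_a|\le4\ln(n+1)f(a)\le4\ln(n+1)\bigl(\bar x+x(I_a\cup S_a)\bigr).$$
Only $O(n)$ different pairs $(I_a,S_a)$ need to be tried. Add $S_a$ to $Z$, delete the nonempty set $I_a\cup S_a$, and repeat in the remaining graph. Each component of $J-Z$ lies in one of the balls $I_a$, and $|Z|\le8\ln(n+1)\,x(V(J))$.

For the second bound we use the theorem of Conroy and Filtser [6]. In an edge-weighted $K_r$-minor-free graph one can sample, in expected polynomial time, a partition into clusters of weak diameter at most $1/4$ with the following property. Each ball of radius $a\le\delta$ is cut with probability $O(a\log r)$, where $0<\delta\le1/4$ is an absolute constant.

Give the edge $uv$ weight $(x_u+x_v)/2$. Put $v$ in $Z$ if $x_v>\delta$ or if its ball of radius $x_v$ is cut. Every edge between clusters loses its endpoint of larger length, so the distance condition holds. Also $\mathbb E|Z|=O(\log r)\,x(V(J))$. Repeat until $|Z|$ is at most twice this bound. ∎

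Fix an integer $\beta\ge1$ as in Lemma 5. Below, $J$ is an induced subgraph of $G$.

**Lemma 6.** Given $J$, $X$ and $s$, we can find a set $Z$ that $4s$-splits $X$ in $J$ and satisfies
$$|Z|\le\beta\bigl(h_\sigma(k)+k|X|/s\bigr)$$
for every ordering $\sigma$ of $J$ and every $0<k\le s$.

*Proof.* Minimize $x(V(J))$ over $x\ge0$ subject to
$$\sum_{y\in X}\max\{0,\,1-\operatorname{dist}_x(v,N[y])\}\le2s\qquad\text{for all }v.$$
With the usual variables for distances, this is a linear program of polynomial size. The indicator vector of the set in Lemma 2 is feasible.

Round an optimal solution with Lemma 5. Let $D$ be connected and disjoint from $Z$, and let $v\in D$. Each $y\in N[D]\cap X$ contributes at least $1/2$ to the constraint at $v$. So there are at most $4s$ such vertices. ∎

### 5.2 Reducing the width

**Lemma 7.** Given $J$ and an integer $k\ge1$, we can find an ordering of width at most $30\beta k$, or correctly report that every ordering has width greater than $k$.

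*Proof.* Put $s=5\beta k$. We extract vertices so that, between steps, each unextracted component $D$ has $|N(D)|\le5s$. If $|N(D)|<5s$, extract any vertex of $D$.

Otherwise apply Lemma 6 with $X=N(D)$. If an ordering of width at most $k$ exists, then $|Z|\le s$, so we may report failure when $|Z|>s$. If $|Z|\le s$, extract $Z\cap D$. This set is nonempty because $Z$ $4s$-splits $N(D)$. The new components have at most $4s+s$ neighbours, and all counts are at most $6s$. ∎

**Lemma 8.** Given an ordering of $J$ of width at most $b$ and an integer $k\ge1$, we can find a set $Z$ and an ordering of $J-Z$ of width at most $60\beta k$ such that $|Z|\le(b/k)\,h_\sigma(k)$ for every ordering $\sigma$ of $J$.

*Proof.* Sweep the given ordering. Mark $u$ if Lemma 7, run on $J[A_u]$ with parameter $2k$, reports failure. Let $Z$ be the union of the marked bags. By Lemma 1, each component of $J-Z$ lies in a set $A_v$ on which Lemma 7 succeeded. Restricting these orderings gives the required ordering.

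Each marked $A_u$ contains more than $k$ vertices with $c_\sigma>k$. Otherwise, ordering its other vertices by $\sigma$ and putting these last would give width at most $2k$. The marked sets $A_u$ are disjoint, so there are at most $h_\sigma(k)/k$ marks. ∎

### 5.3 The algorithm

The scale $k$ runs down through the powers of two. After phase $k$, with $w=60\beta k$, we maintain:

- an ending $X_k$ of $V$ such that each component of $G-X_k$ has at most $4w$ neighbours;
- an ordering of $G-X_k$ of width at most $w$.

At an initial scale $k\ge n$, the empty ending and any ordering will do.

At the start of phase $k$, the two bounds are $8w$ and $2w$. Fix any ordering $\sigma$ of $G$ for the analysis. By (F3), restricting it to an induced subgraph does not increase $h_\sigma$.

1. Apply Lemma 8 to $G-X_{2k}$. It returns a set of at most $120\beta h_\sigma(k)$ vertices. Extract a superset of it by Lemma 3, using the old ordering of width at most $2w$. The resulting ending $X'$ has
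$$|X'|\le|X_{2k}|+360\beta h_\sigma(k).$$
Components have at most $14w$ neighbours throughout, and we now have an ordering of $G-X'$ of width at most $w$.

2. Apply Lemma 6 to $G$ and $X'$ with $s=w/4=15\beta k$. It returns a set $Z$ with $|Z|\le\beta h_\sigma(k)+|X'|/15$. Extract a superset of $Z\setminus X'$ by Lemma 3, using the new ordering of $G-X'$. Call the resulting ending $X_k$.

Each remaining component has at most $w$ neighbours in $X'$ and at most $3w$ others, so the invariants are restored. Every vertex extracted in phase $k$ has count at most $17w+1\le\alpha k$, where $\alpha=1080\beta$. Moreover,
$$|X_k|\le\tfrac65|X_{2k}|+435\beta\,h_\sigma(k).\tag{5}$$

After phase $1$, output the ordering $\pi$ that lists $G-X_1$ in the maintained order and then $X_1$. Vertices outside $X_1$ have count at most $300\beta$. There are $O(\log n)$ phases, each using polynomial time and polynomially many calls to Lemma 5.

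For $t>0$ let $S=\sum_{k>t}k|X_k|$, summed over the phases. By (5),
$$S\le\tfrac35S+435\beta\sum_{k>t}k\,h_\sigma(k)\le\tfrac35S+870\beta\,T_\sigma(t).$$
Thus $S\le2175\beta\,T_\sigma(t)$.

If $t\ge1$, every vertex of count greater than $\alpha t$ was extracted in a phase $k>t$. Hence
$$T_\pi(\alpha t)\le\alpha S=O(\beta^2)\,T_\sigma(t).$$
If $t<1$, the vertices outside $X_1$ add at most $300\beta n\le300\beta\,T_\sigma(t)$. So $\pi$ is $(O(\beta),O(\beta^2))$-universal. This proves Theorem 2. ∎

## 6. Proof of Theorem 3

The fill can be much smaller than $n+m$, so (1) does not by itself approximate it. The following lemma bridges this gap for sparse graphs.

**Lemma 9.** Let $G$ be $d$-degenerate, with $d\ge1$, and let $\pi$ be $(\alpha,\gamma)$-universal. Put $K=4\alpha d$. Every minimal triangulation $H\subseteq H_\pi$ of $G$ has at most $(4\gamma+K^2+2K)\varphi$ fill edges.

*Proof.* First, every ordering $\sigma$ satisfies
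$$T_\sigma(4d)\le4\operatorname{fill}(\sigma).\tag{6}$$
To see this, let $U$ be the union of its bags of size greater than $4d$. The graph $H_\sigma[U]$ has minimum degree at least $4d$, whereas $G[U]$ has at most $d|U|$ edges. So at least half the edges of $H_\sigma[U]$ are fill edges. Also $H_\sigma[U]$ has at least $\sum_{c_\sigma(v)>4d}(c_\sigma(v)-1)\ge T_\sigma(4d)/2$ edges. This proves (6).

Now let $\sigma$ have minimum fill, and let $F$ be its set of $\varphi$ fill edges. Suppose $u$ is incident with a fill edge of $H$ but with no edge of $F$.

We claim that some component $D$ of $G-N_G[u]$ has two neighbours $a,a'$ that are nonadjacent in $H$ (compare [3]). Otherwise, glue each graph $H[N_G[D]]$ to $H[N_G[u]]$ along the clique $N_G(D)$. The result is a chordal graph between $G$ and $H$ with no fill at $u$, contradicting minimality.

We have $aa'\in F$. If not, a shortest $a$–$a'$ path in $H_\sigma$ with interior in $D$ would form, together with $u$, a chordless cycle of length at least four.

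So $u$ is a common neighbour of a pair in $F$ that is nonadjacent in $H$. The common neighbours of such a pair form a clique of $H$, and hence of $H_\pi$. A clique of $H_\pi$ contains at most $K$ vertices with $c_\pi\le K$, since they all lie in the bag of the first of them. Including the endpoints of $F$, at most $(K+2)\varphi$ vertices with $c_\pi\le K$ are therefore incident with fill edges of $H$.

Charge each fill edge of $H$ to its earlier endpoint in $\pi$. A vertex $v$ is charged at most $c_\pi(v)$ times. The total is at most $K(K+2)\varphi+T_\pi(K)$, and $T_\pi(K)\le\gamma\, T_\sigma(4d)\le4\gamma\varphi$. ∎

A minimal triangulation inside $H_\pi$ can be found by deleting fill edges one at a time while chordality is preserved [19]. With Section 5, Lemma 9 gives the ratio $O(d^2\beta^2)$. The three bounds of Theorem 3 follow.

- In general, take $\beta=O(\log n)$.
- For $K_r$-minor-free graphs, $\beta=O(\log r)$ and $d=O(r\sqrt{\log r})$ [20].
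- The algorithm of [16] finds an ordering with fill at most $8\varphi^2$. By (6), its width $w$ is at most $\max\{4d,32\varphi^2\}$. By (F3), $G$ has no $K_{w+1}$ minor, so we may take $\beta=O(\log(d+\varphi))$ when $\varphi\ge1$. When $\varphi=0$ the output has no fill. ∎

## 7. Proof of Theorem 4

Bonnet [4] proves that, for every fixed $g>1$, it is NP-hard to distinguish the following cases for a cubic graph $J$ on $\nu$ vertices and a positive integer $k$.

- **Yes:** $J$ has treedepth at most $k$.
- **No:** $J$ is connected, and every set whose removal leaves only components of size at most $\nu/2$ has more than $gk$ vertices.

His Theorem 1 states the second case in terms of treewidth. The form above is what his Proposition 6 and his proof of Theorem 1 establish.

Build $G$ from $N=2\nu^2$ disjoint copies of $J$ and an independent set $Q=\{q_v:v\in V(J)\}$. Join $q_v$ to every copy of $v$. The graph $G$ is 4-degenerate.

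In the yes case, eliminate each copy from the leaves up along a treedepth forest of height at most $k$, and eliminate $Q$ last. The count of a vertex in a copy is at most $k$ plus its number of descendants. So the counts in one copy sum to at most $2k\nu$, and each is at most $2\nu$. Hence
$$\operatorname{cost}_p\le Nk(2\nu)^p+\nu^{p+1}\le2Nk(2\nu)^p.$$

In the no case, note that $gk<\nu$, and let $\pi$ be any ordering. We show that $\operatorname{cost}_p(\pi)\ge Ngk(\nu/2)^p$.

Suppose two vertices of $Q$ are nonadjacent in $H_\pi$. They are separated by a clique of $H_\pi$, which must meet all $N$ copies. Then $\operatorname{cost}_p(\pi)\ge(N/2)^{p+1}\ge N\nu(\nu/2)^p$, as required.

Otherwise $Q$ is a clique of $H_\pi$. Some perfect elimination ordering of $H_\pi$ ends with $Q$, and all its perfect elimination orderings have the same multiset of counts in $H_\pi$ [18]. So we may assume, without increasing the cost, that $Q$ comes last in $\pi$.

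In each copy, consider the vertices with $|C_\pi(v)|>\nu/2$. By (F2), removing them leaves components of size at most $\nu/2$, so there are more than $gk$ of them. Each has more than $\nu/2$ vertices of $Q$ in its bag. This gives the required bound.

The gap between the two cases is at least $g/(2\cdot4^p)$, and $g$ is arbitrary. Finally, an approximation for fill gives the same ratio for $\operatorname{cost}_1=n+m+\operatorname{fill}$. ∎

## 8. What remains open

The constants in Theorems 1 and 2 are large, and I have not tried to optimize them. The best constants relating nonzeros and operations exceed one [15], but their values are unknown. For dense graphs, Theorem 2 approximates the total number of nonzeros, not the fill alone. Whether the fill alone has a polylogarithmic approximation on all graphs remains open.
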